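\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\stage}{stage}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\OBJ}{\mathrm{OBJ}}
\newcommand{\eps}{\varepsilon}

\title{SOS lower bounds with hard constraints:\\ low degree is enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A central conjecture in average-case complexity says that if a solution can be planted without low-degree polynomials noticing, then the Sum-of-Squares (SOS) method cannot certify that no solution exists. We prove this for every product null distribution, when the planted instance is subjected to an arbitrarily small constant amount of coordinatewise noise. The only hypothesis is a bound on the scalar low-degree advantage at degree $D$. The conclusion holds against every semidefinite relaxation of size $\exp(D/\polylog D)$, and the resulting pseudodistribution exactly satisfies all hard constraints on the solution that do not depend on the instance.

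As applications, SOS lower bounds for random CSPs survive arbitrary global constraints with enough solutions, and no semidefinite relaxation of size $\exp(n/\polylog n)$ beats the spectral bound for the Sherrington--Kirkpatrick model. We also determine the SOS value of a random tensor up to logarithmic factors at every degree.
\end{abstract}

\section{Introduction}

Suppose we are handed a random 3XOR instance with $n$ variables and $1000n$ constraints, and are asked to certify that no assignment of Hamming weight exactly $n/2$ satisfies $90\%$ of them. The statement is true with high probability, and there are two standard ways to argue that certifying it is hard.

One is to show that the Sum-of-Squares (SOS) method fails. Kothari, O'Donnell and Schramm~\cite{KOS} did this by encoding the weight constraint as a matching of local constraints and then revisiting the lower bound of~\cite{KMOW}. The other is to plant a good balanced assignment and check that no low-degree polynomial in the instance notices. This takes a few lines, and the weight constraint plays almost no part in it. On its face, however, it says nothing about semidefinite programs.

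In this paper we show that the second kind of argument implies the first, whenever the random instance has independent coordinates and the problem tolerates a little noise.

\paragraph{From low-degree polynomials to SOS.}
The pseudocalibration method of~\cite{BHK} turns a planted distribution into a candidate SOS solution. The difficulty is to show that the candidate is positive semidefinite. This has been done problem by problem, usually through long analyses of structured random matrices~\cite{BHK,GJJ,PR}.

It was conjectured in~\cite{HKP} (see also~\cite{Hop,RSS}) that such analyses are unnecessary: SOS should fail whenever low-degree scalar polynomials do. The closest general theorem is also from~\cite{HKP}. For problems that are robust to subsampling, it converts a bounded-coefficient SOS refutation into a low-degree \emph{matrix} polynomial whose top eigenvalue detects the planting. A bound on scalar polynomials does not rule this out. Nor can one hope to treat all algorithms at once, since low-degree predictions are known to fail for certain algebraic ones~\cite{HW,BHJK}.

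\paragraph{Hard constraints.}
It is one thing for $\sum_i x_i$ to have pseudoexpectation $n/2$, and another for it to equal $n/2$ with pseudovariance zero. The paper~\cite{KOS} achieves the latter for random CSPs and asks for further ways of handling such constraints. For planted clique, doing so took a separate construction~\cite{Pang}.

Our pseudodistribution is a signed measure on the set $X$ of admissible solutions. It therefore satisfies every identity that holds on $X$. The set $X$ may be defined by cardinality constraints, by parity checks, or by anything else that is fixed before the instance is drawn.

\paragraph{The idea.}
By duality, the candidate solution is nearly positive semidefinite if it has nearly nonnegative correlation with every bounded positive semidefinite function $B$ of the instance. We approximate the noisy version of $B$ by a low-degree matrix polynomial $P$ that is positive semidefinite at \emph{every} instance. On polynomials, the candidate agrees with the true planted distribution, so its correlation with $P$ is nonnegative. The squared norm of the remaining error is a scalar low-degree polynomial that is tiny under the null distribution. By hypothesis it is also tiny under the planted one.

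The approximation rests on a recent lemma of Kothari and Lin~\cite{KL}: on the uniform Boolean cube, a noisy positive semidefinite function has a factorization with small Fourier moments. They used it to prove worst-case lower bounds $\exp(\widetilde\Omega(n))$ on semidefinite relaxations of CSPs, improving on~\cite{LRS}. (See~\cite{OAI} for a related result on matchings.) We need to go beyond their lemma in two ways. First, we extend it to arbitrary product spaces and to one-sided noise. Second, we need control in a higher norm than $L^2$, which the ordinary Fourier truncation does not give at small noise. We obtain it from a softer truncation.

\subsection{Statement of main theorems}

Full definitions are in Section~\ref{sec:prelims}. Let $X$ be a finite set of solutions. A \emph{relaxation of size $r$} is any map $A$ from $X$ to the $r\times r$ positive semidefinite matrices. An \emph{$A$-pseudodistribution} is a signed measure on $X$ of total mass $1$ under which $A$ has positive semidefinite expectation. Degree-$d$ SOS on $n$ variables is a relaxation of size at most $(n+1)^{d/2}$.

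Let $\nu'$ be a product distribution on instances and let $\mu$ be a planted distribution on solution--instance pairs. The \emph{advantage} $\Adv_D(\mu,\nu')$ is the largest planted expectation of a degree-$D$ function of the instance with unit norm under $\nu'$. Applying noise of rate $\tau$ to the instance turns $\nu'$ into $\nu$ and $\mu$ into $\mu_\tau$. For the usual resampling noise, $\nu=\nu'$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $A$ be a relaxation of $X$ of size $r$, let $0<\tau\le1$, and let $L\ge2$ be an integer. Put
\[
 D=\big\lceil L\,(C\ln L/\tau)^C\big\rceil,\qquad K=\Adv_D(\mu,\nu'),\qquad \eta=r^2DKe^{-L},
\]
and assume $\eta\le1$. Then to each instance $I$ one can assign a signed measure $\Lambda_I$ on $X$ such that:
\begin{enumerate}
\item[(a)] $\Lambda_I[A]\succeq0$ and $\Lambda_I[1]\ge0$ for every $I$.
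\item[(b)] If $|f(x,I)|\le1$ and $f$ has degree at most $L$ in $I$, then
$\big|\E_{I\sim\nu}\Lambda_I[f(\cdot,I)]-\E_{\mu_\tau}f\big|\le\eta$.
\item[(c)] $\Lambda_I[1]=h(I)+\lambda(I)$, where $\E_\nu h=1$, $\E_\nu h^2\le K^2$, $\lambda\ge0$ and $\E_\nu\lambda\le\eta$.
\end{enumerate}
\end{theorem}

For constant $\tau$, the error $\eta$ is negligible once $r,K\le\exp(D/\polylog D)$. In particular the advantage may be very large. No symmetry is assumed, and the dependence of $f$ on $x$ is arbitrary.

Write $\val_A(I)$ for the supremum of $\pE[\OBJ(\cdot,I)]$ over $A$-pseudodistributions.

\begin{corollary}\label{cor:value}
In the setting of Theorem~\ref{thm:main}, suppose $\OBJ(x,I)$ has degree at most $L$ in $I$, and that $|\OBJ|\le M$ and $\val_A\le M$ everywhere. Let $\beta=\E_{\mu_\tau}\OBJ$. If $10M\eta\le\gamma\le M$, then
\[
 \Pr_{I\sim\nu}\big[\val_A(I)>\beta-\gamma\big]\ge\Big(\frac{\gamma}{6MK}\Big)^2 .
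\]
\end{corollary}

In applications, concentration of measure boosts this probability to $1-o(1)$. Our first application removes all restrictions on the form of the global constraints in the example above.

\begin{theorem}\label{thm:csp}
Fix $\eps>0$, $t\ge3$ and $P:\{\pm1\}^k\to\{0,1\}$. Suppose $P$ has expectation $\beta$ under some $(t-1)$-wise uniform distribution. Let $\Delta\ge1$ and
\[
 \ell=\frac{n}{\Delta^{2/(t-2)}\ln^{C+1}n},
\]
and assume $\ell\ge\ln n$. Let $X\subseteq\{\pm1\}^n$ be any set of density at least $e^{-\ell}$, and let $A$ be any relaxation of $X$ of size at most $e^\ell$. Then for a random instance of $\mathrm{CSP}(P^\pm)$ with $\Delta n$ constraints, with high probability some $A$-pseudodistribution satisfies a $\beta-\eps$ fraction of the constraints in pseudoexpectation.
\end{theorem}

\begin{remark}
In~\cite{KOS} the set $X$ is a Hamming layer within $O(\sqrt n)$ of the middle, and the relaxation is SOS. Theorem~\ref{thm:csp} allows any large $X$ and any relaxation. It loses logarithmic factors in the degree and $\eps$ in the objective, and it does not make the objective an exact identity. Lower bounds for general \emph{linear} relaxations of random CSPs were proved in~\cite{BR}.
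\end{remark}

Since the noise may be arbitrarily small, we also obtain sharp constants. Let $W$ be a GOE matrix, scaled so that its limiting spectrum is $[-2,2]$. The maximum of $x^\top Wx/n$ over $\{\pm1\}^n$ is about $1.53$, while the top eigenvalue certifies only $2$.

\begin{theorem}\label{thm:sk}
Fix $\eps>0$ and let $\ell=n/\ln^{C+1}n$. Let $X\subseteq\{\pm1\}^n$ have density at least $e^{-\ell}$, and let $A$ be a relaxation of $X$ of size at most $e^\ell$. With high probability some $A$-pseudodistribution has $\pE[x^\top Wx]\ge(2-\eps)n$.
\end{theorem}

This was known for SOS of degree $n^\delta$, for a small $\delta>0$~\cite{GJJ}.

\begin{theorem}\label{thm:tensor}
Fix $k\ge3$ and let $\ln n\le\ell\le n$. Let $A$ be a relaxation of $\{\pm1\}^n$ of size at most $e^\ell$, and let $G\in\{\pm1\}^{n^k}$ be a uniformly random tensor. With high probability some $A$-pseudodistribution has
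\[
 \pE\langle G,x^{\otimes k}\rangle\ \ge\ \frac{n^{3k/4}}{\ell^{(k-2)/4}\,\polylog n}.
\]
\end{theorem}

This matches the SOS upper bounds of~\cite{BGL,RRS} up to logarithmic factors, at every degree. The lower bounds of~\cite{HKP,PR} lose a polynomial factor.

Finally, constraints that depend on the instance can be satisfied up to a very small error (Corollary~\ref{cor:constraints}). Here is an example.

\begin{theorem}\label{thm:clique}
Fix $0<\delta<1/2$. Let $k=\lfloor n^{1/2-\delta}\rfloor$ and $\ell=\ln^2n/(\ln\ln n)^{C+2}$. Let $A$ be a relaxation, of size at most $e^\ell$, of the family of $k$-subsets of $[n]$. With high probability over $G(n,1/2)$, there is an $A$-pseudodistribution under which the number of non-edges inside the subset has pseudoexpectation at most $e^{-\ell}$.
\end{theorem}

For SOS itself, exact versions are known~\cite{BHK,Pang}. Theorem~\ref{thm:clique} applies to all relaxations, and its deduction from Theorem~\ref{thm:main} takes a paragraph.

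\subsection*{Organization of this paper}
Section~\ref{sec:prelims} fixes definitions. Section~\ref{sec:roots} constructs nearly low-degree square roots, and Section~\ref{sec:trunc} constructs the soft truncation. Section~\ref{sec:main} combines them to prove Theorem~\ref{thm:main} and its corollaries. The applications are in Sections~\ref{sec:csp} and~\ref{sec:apps}, and open questions are in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Degree.}
An instance is a point of a product of finitely many standard Borel probability spaces. Every square-integrable function $F$ with values in a Hilbert space has an orthogonal (Efron--Stein) decomposition $F=\sum_SF^{=S}$. Here $F^{=S}$ depends only on the coordinates in $S$ and has mean zero in each of them.

We write $F^{>D}=\sum_{|S|>D}F^{=S}$, and say that $F$ has \emph{degree} at most $D$ if $F^{>D}=0$. Equivalently, $F$ is a sum of functions of $D$ coordinates each. For Boolean coordinates this is polynomial degree; in general it is the coordinate degree of~\cite{Hop,Kun}. The degree of a product is at most the sum of the degrees. Matrices carry the Frobenius norm $|\cdot|$ unless we say otherwise, and $\|F\|_q=(\E|F|^q)^{1/q}$.

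\paragraph{Planted distributions.}
A planted distribution $\mu$ draws $x\in X$, and then draws an instance $I'$ with some density $\rho_x\in L^2(\nu')$. Its advantage is
\[
 \Adv_D(\mu,\nu')=\sup\big\{\E_\mu g(I'):\ \deg g\le D,\ \E_{\nu'}g^2\le1\big\}
 =\big\|(\E_x\rho_x)^{\le D}\big\|_2 .
\]
Suppose the coordinates are independent given $x$, with densities $\rho_{x,i}$, and put $\kappa_i(x,x')=\langle\rho_{x,i},\rho_{x',i}\rangle-1$. Since $\rho_x^{=S}=\prod_{i\in S}(\rho_{x,i}-1)$, we have
\begin{equation}\label{eq:adv}
 \Adv_D(\mu,\nu')^2=\E_{x,x'}\sum_{|S|\le D}\prod_{i\in S}\kappa_i(x,x'),
\end{equation}
where $x,x'$ are independent.

\paragraph{Noise.}
We allow two kinds of noise. The second is useful because it can preserve constraints such as ``$x$ is a clique''.

\begin{definition}
\emph{Noise of rate $\tau$} acts independently on the coordinates of $I'\sim\nu'$ in one of two ways.
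\begin{itemize}
\item \emph{Resampling:} each coordinate is redrawn from its marginal with probability $1-e^{-\tau/2}$.
\item \emph{Thinning:} the coordinates are nonconstant bits, and each $1$ is changed to $0$ with the probability that multiplies the odds $\Pr[1]/\Pr[0]$ by $e^{-\tau}$.
\end{itemize}
The result is $I\sim\nu$. We write $Tf(I')=\E[f(I)\mid I']$.
\end{definition}

Either kind of noise is a composition of $p$ steps of rate $s=\tau/p$. We write the resulting Markov chain as $Y(0)=I,\ Y(1),\dots,\ Y(p)=I'$. For $a\le b$ and every $f$ with $\E f(Y_i(a))=0$,
\begin{equation}\label{eq:decay}
 \E\Big[\E[f(Y_i(a))\mid Y_i(b)]^2\Big]=e^{-s(b-a)}\,\E f(Y_i(a))^2 .
\end{equation}
For resampling this is immediate. For thinning, the squared correlation of nested bits with means $q\le q'$ is $q(1-q')/(q'(1-q))$, which is the ratio of their odds. It follows that $T$ maps $S$-components to $S$-components and multiplies their norms by $e^{-\tau|S|/2}$.

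\paragraph{Relaxations.}
For a signed measure $\Lambda$ on $X$, write $\Lambda[f]=\sum_x\Lambda(x)f(x)$. If $\Lambda[1]=1$ and $\Lambda[A]\succeq0$, then $\Lambda$ is an $A$-pseudodistribution and we write $\pE$ for $\Lambda[\cdot]$.

Take $A=vv^\top$, where $v$ lists the monomials of degree at most $d/2$. Then $\pE$ is a degree-$d$ SOS pseudoexpectation. If $Q(x)=b$ on $X$, then $\pE[(Q-b)R]=0$ for every $R$, so the identity holds with pseudovariance zero.

More generally, consider a semidefinite extended formulation in the sense of~\cite{LRS}. It consists of an affine slice of the positive semidefinite cone containing a point $A(x)$ for each $x\in X$, with affine objectives that agree with $\OBJ(x,I)$ at $A(x)$. The matrix $\pE[A]$ is feasible for it and has value $\pE[\OBJ]$. So our lower bounds apply to all such formulations.

We will freely add diagonal blocks to $A$, as this only shrinks the set of pseudodistributions.

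\section{Low-degree square roots}\label{sec:roots}

For a real Hilbert space $H$ and $F\in H^r$, let $FF^\top$ be the $r\times r$ Gram matrix of the entries of $F$. Thus $|F|^2=\tr FF^\top$. If $F$ is a function of the instance, we call it a \emph{square root} of $FF^\top$.

\begin{lemma}\label{lem:root}
Let $0<\tau\le1$, let $p\ge1$ be an integer, and let $D_1=\lceil200(\log_2p+2)^2p/\tau\rceil$. If $B(I)$ is an $r\times r$ matrix function with $0\preceq B\preceq\mathrm{Id}$, then $TB$ has a square root $F$ with
\[
 \|F^{>D_1}\|_2^2\le r(3/4)^p .
\]
\end{lemma}

We start from $B^{1/2}$ and apply the noise gradually. The noise reveals which components have high degree. We set those aside, take a new square root of what was set aside, and recurse.

This recursion, its first step and its dyadic schedule are due to Kothari and Lin~\cite[Section~3.1]{KL}, who treat the uniform cube and bound every remainder pointwise. Our change is to use a potential that combines a pointwise bound with an average bound. All remainders but the first can then be estimated by orthogonality alone, which works on any product space.

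\begin{proof}
For a bounded positive semidefinite function $B$, let $m(B)$ be the essential supremum of its operator norm, and set
\[
 \Phi(B)=\big(m(B)\cdot\E\tr B\big)^{1/2}.
\]
Since $\tr B\le r\,m(B)$, we have $\E\tr B\le\sqrt r\,\Phi(B)\le r\,m(B)$. Put $s=\tau/p$. We prove the following by induction on $u\le p$, for every stretch $Y(0),\dots,Y(u)$ of $u$ consecutive steps of the chain (reindexed to start at $0$):
\begin{equation}\label{eq:ind}
 \E[B(Y(0))\mid Y(u)]\ \text{ has a square root $F$ with }\ \|F^{>D_1}\|_2^2\le\sqrt r\,\Phi(B)(3/4)^u .
\end{equation}
The case $u=p$ gives the lemma. For $u=0$ take $F=B^{1/2}$. Now let $u\ge1$ and $b=B^{1/2}(Y(0))$.

\paragraph{Marking times.}
Let $P_{i,a}$ be conditional expectation given all the variables of the chain except $Y_i(0),\dots,Y_i(a-1)$. These projections commute, and $P_{i,0}$ is the identity. Put $Q_{i,a}=P_{i,a-1}-P_{i,a}$ for $1\le a\le u$, and $Q_{i,\infty}=P_{i,u}$.

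For a vector $t$ with entries $t_i\in\{1,\dots,u,\infty\}$, let $b_t=\big(\prod_iQ_{i,t_i}\big)b$. Then $b=\sum_tb_t$, and the terms are orthogonal. We say that $t$ \emph{marks} coordinate $i$ at time $t_i$.

\begin{claim}\label{clm:marks}
\begin{enumerate}
\item[(i)] If $t$ and $t'$ differ in their marks up to time $a\le u$, then
\[
 \E[b_tb_{t'}^\top\mid Y(a),\dots,Y(u)]=0 .
\]
\item[(ii)] Let $t^S$ be random with independent entries, where $\Pr[t^S_i>a]=e^{-sa}$ for $i\in S$ and $a\le u$, and $t^S_i=\infty$ for $i\notin S$. Then $\|b_t\|_2^2=\sum_S\|b^{=S}\|_2^2\Pr[t^S=t]$.
\end{enumerate}
\end{claim}
\begin{proof}
For (i), by symmetry there is an $i$ with $t_i<t'_i$ and $t_i\le a$. The projection $P_{i,t_i}$ fixes $b_{t'}$ and kills $b_t$, so it kills their product. Its $\sigma$-field contains $Y(a),\dots,Y(u)$.

For (ii), consider the quadratic form $\langle f,P_{i,a}f\rangle$ on functions of $Y_i(0)$. By the Markov property and~\eqref{eq:decay}, it equals $(\E f)^2+e^{-sa}\operatorname{Var}f$. Take differences in $a$, and then take the tensor product over $i$.
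\end{proof}

\paragraph{Setting components aside.}
Let $J=\lfloor\log_2u\rfloor$, and define
\[
 q_j=1-e^{-s2^j},\qquad \theta_j=200(j+1)^2/s .
\]
Set $\stage(t)=0$ if $t$ marks any coordinate at time $1$. Otherwise, let $\stage(t)$ be the least $j\in\{1,\dots,J\}$ such that $t$ marks more than $\theta_jq_j$ coordinates by time $2^j$. If there is no such $j$, set $\stage(t)=\infty$.

\begin{claim}\label{clm:chernoff}
For every $S$ and $1\le j\le J$, we have $\Pr[\stage(t^S)=j]\le e^{-6\cdot2^j}$. If $|S|>D_1$, then $\Pr[\stage(t^S)=\infty]\le e^{-6u}$.
\end{claim}
\begin{proof}
For $j\le J$, the number of marks by time $2^j$ is $\mathrm{Bin}(|S|,q_j)$. Also $q_j\ge s2^{j-1}$, because $s2^j\le\tau\le1$. For $j\ge1$, let $m_j=(\theta_{j-1}+\theta_j)/2$ and $g=(\theta_j-\theta_{j-1})/2$. Then $g\ge100(j+1)/s$, so $g^2/(2\theta_j)\ge25/s$.

If $|S|\le m_j$, the Chernoff bound shows that there are more than $\theta_jq_j$ marks by time $2^j$ with probability at most
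\[
 \exp(-g^2q_j/(2\theta_j))\le\exp(-25\cdot2^{j-1}).
\]
If $|S|>m_j$, we look at the previous checkpoint instead. To have stage greater than $j-1$, there must be at most $\theta_{j-1}q_{j-1}$ marks by time $2^{j-1}$. This has probability at most
\[
 \exp(-g^2q_{j-1}/(2m_j))\le\exp(-25\cdot2^{j-2}).
\]
This proves the first assertion. The last estimate also holds for $j=J+1$, and it gives the second assertion because $D_1\ge m_{J+1}$ and $2^{J+1}>u$.
\end{proof}

Let $b^{(j)}$ be the sum of the $b_t$ with $\stage(t)=j$. For $j\le J$, whether $\stage(t)=j$ depends only on the marks up to time $2^j$. So $b^{(j)}$ is obtained from $b$ using only the $P_{i,a}$ with $a\le2^j$, and by the Markov property it is a function of $Y(0),\dots,Y(2^j)$. Define
\[
 Z_j=\E\big[b^{(j)}b^{(j)\top}\mid Y(2^j)\big].
\]
By Claim~\ref{clm:marks}(i), the cross terms between $b^{(j)}$ and every other stage vanish given $Y(2^j),\dots,Y(u)$. Therefore $0\preceq Z_j\preceq\E[B\mid Y(2^j)]$, and
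\begin{equation}\label{eq:split}
 \E[B\mid Y(u)]=\sum_{j=0}^J\E[Z_j\mid Y(u)]+\E\big[b^{(\infty)}b^{(\infty)\top}\mid Y(u)\big].
\end{equation}

\paragraph{Bounding the pieces.}
We have $b^{(0)}=b-\E[b\mid Y(1)]$, so $Z_0$ is the conditional variance of $b$. With $c=\sqrt{m(B)}/2$,
\[
 Z_0\preceq\E[(b-c\,\mathrm{Id})^2\mid Y(1)]\preceq c^2\,\mathrm{Id}.
\]
Also $\E\tr Z_0\le\E\tr B$. Hence $\Phi(Z_0)\le\Phi(B)/2$.

For $j\ge1$ we have $m(Z_j)\le m(B)$. Claims~\ref{clm:marks}(ii) and~\ref{clm:chernoff} give $\E\tr Z_j\le e^{-6\cdot2^j}\E\tr B$. Hence $\Phi(Z_j)\le e^{-3\cdot2^j}\Phi(B)$.

For the last term of~\eqref{eq:split}, realize the chain in coordinate $i$ as a function of $Y_i(u)$ and an independent random seed $\omega_i$. Given $Y(u)=y$, the rows of $b^{(\infty)}$ are elements of $L^2(\omega;\mathbb R^r)$. They form a square root $F_\infty(y)$ of that term. The contribution of $b^{=S}$ to $F_\infty$ depends only on $y_S$, so the components with $|S|\le D_1$ contribute nothing to $F_\infty^{>D_1}$. Applying Claim~\ref{clm:marks}(ii) to $b^{>D_1}$, and then Claim~\ref{clm:chernoff}, we get
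\[
 \|F_\infty^{>D_1}\|_2^2\le e^{-6u}\E\tr B\le e^{-6u}\sqrt r\,\Phi(B).
\]

Finally, apply~\eqref{eq:ind} to each $Z_j$ with its remaining $u-2^j$ steps, and take the direct sum of all the square roots. By~\eqref{eq:split} this is a square root of $\E[B\mid Y(u)]$. Its squared tail is at most $\sqrt r\,\Phi(B)(3/4)^u$ times
\[
 \frac12\cdot\frac43+\sum_{j\ge1}\Big(\frac{4}{3e^3}\Big)^{2^j}+\Big(\frac4{3e^6}\Big)^u<1 .
\]
This completes the induction.
\end{proof}

\section{Soft truncation}\label{sec:trunc}

It is tempting to replace $F$ by $F^{\le D_1}$. The resulting error is small in $L^2$, but its higher norms can be exponentially large, and we will need to square it twice. In this section we construct a truncation whose error is small in $L^8$.

For complex $z$, let $U_zF=\sum_Sz^{|S|}F^{=S}$, complexifying $H$ if necessary. We use the fact that $U_z$ is a contraction on a complex region. The first lemma is a variant of a standard step in Bourgain's symmetrization argument (see~\cite[Section~10.4]{OD}). Composing with an analytic map into such a region is a device familiar from~\cite{Bar}, and from~\cite{EI} in the case of the cube.

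\begin{lemma}\label{lem:cone}
There is an absolute $c\in(0,1)$ such that $U_z$ is a contraction on $H$-valued $L^{16}$, on every product space, whenever $z=1-\lambda+\lambda\zeta$ with $0\le\lambda\le1$ and $|\zeta|\le c$.
\end{lemma}
\begin{proof}
By Fubini it suffices to treat one coordinate. There $U_z$ is affine in $z$ and $U_1$ is the identity, so it suffices to treat $|z|\le c$. Let
\[
 R(a,v)=|a+v|^{16}-|a|^{16}-16|a|^{14}\operatorname{Re}\langle a,v\rangle .
\]
By Taylor's formula, $R(a,v)$ is within constant factors of $|v|^2\int_0^1(1-t)|a+tv|^{14}\,dt$. Since $\big||a|-t|v|\big|\le|a+tv|\le|a|+|v|$, this is within constant factors of $|v|^2(|a|+|v|)^{14}$. Hence $R(a,zv)\le R(a,v)$ when $|z|$ is at most a small absolute constant.

Now write $F=a+V$ with $a$ constant and $\E V=0$. Then
\[
 \E|a+zV|^{16}=|a|^{16}+\E R(a,zV)\le|a|^{16}+\E R(a,V)=\E|F|^{16}.\qedhere
\]
\end{proof}

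\begin{lemma}\label{lem:trunc}
There is an absolute integer $C_1$ such that the following holds for all integers $D_1\ge L\ge1$. There are an integer $D_2\le L(C_1D_1/L)^{C_1}$ and numbers $\pi(j)\in[0,1]$, equal to $1$ for $j\le L$ and to $0$ for $j>D_2$, such that on every product space the operator $\Pi F=\sum_S\pi(|S|)F^{=S}$ satisfies
\[
 \|F\|_\infty\le1\ \text{ and }\ \|F^{>D_1}\|_2\le e^{-C_1L}
 \quad\Longrightarrow\quad
 \|F-\Pi F\|_8\le4D_2e^{-L}.
\]
\end{lemma}
\begin{proof}
Let $c$ be as in Lemma~\ref{lem:cone}. Fix $\alpha\in(0,1/2]$ so small that $2^\alpha-1+2^\alpha\alpha\pi/2\le c/2$. Fix $a\ge1$ with $2e^{-a}\le c/2$. Put
\[
 b=14a+7,\qquad M=\big\lceil(2e^{1+b}D_1/L)^{1/\alpha}\big\rceil,\qquad D_2=LM .
\]
Note that $M\ge2a$. We take $C_1\ge b$ large enough that the stated bound on $D_2$ holds.

The function $\varphi(w)=1-(1-w)^\alpha$ is the generating function of a positive integer random variable $N$, with
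\[
 \Pr[N>k]=\prod_{i\le k}(1-\alpha/i)\le(k+1)^{-\alpha}.
\]
Let $N'=\min(N,M)$, so that $\E N'\le2M^{1-\alpha}$, and let $\varphi_M$ be its generating function. For independent copies $N'_1,N'_2,\dots$, define
\[
 \pi(j)=\Pr[N'_1+\dots+N'_j\le D_2].
\]
Since $1\le N'\le M$, this is $1$ for $j\le L$ and $0$ for $j>D_2$.

\paragraph{The error in $L^2$.}
For $j\le D_1$, the sum of $j$ copies of $N'/M\in[0,1]$ has mean at most $2D_1M^{-\alpha}\le Le^{-1-b}$. The Chernoff bound gives $1-\pi(j)\le e^{-bL}$. So $\|F-\Pi F\|_2\le2e^{-bL}$.

\paragraph{The error in $L^{16}$.}
Let $|w|=1-a/M$, and put $v=(1-w)^\alpha$ and $\lambda=\min(|v|,1)$. Then $\lambda\ge(a/M)^\alpha$. Also $|v|\le2^\alpha$ and $|\arg v|\le\alpha\pi/2$, so $|\lambda-v|\le c\lambda/2$ by the choice of $\alpha$. Moreover,
\[
 |\varphi_M(w)-\varphi(w)|\le2\Pr[N>M]\,|w|^M\le2M^{-\alpha}e^{-a}\le c\lambda/2 .
\]
Since $\varphi(w)=1-v$, we conclude that $\varphi_M(w)=1-\lambda+\lambda\zeta$ with $|\zeta|\le c$. Thus $U_{\varphi_M(w)}$ is a contraction on $L^{16}$.

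By Cauchy's estimate, the coefficient of $w^k$ in the operator polynomial $U_{\varphi_M(w)}$ has norm at most $(1-a/M)^{-k}\le e^{2ak/M}$. The operator $\Pi$ is exactly the sum of the coefficients with $k\le D_2$. So $\|F-\Pi F\|_{16}\le(D_2+2)e^{2aL}$.

H\"older's inequality now gives
\[
 \|F-\Pi F\|_8\le\|F-\Pi F\|_2^{1/7}\|F-\Pi F\|_{16}^{6/7}
 \le2^{1/7}(D_2+2)e^{2aL-bL/7}\le4D_2e^{-L}.\qedhere
\]
\end{proof}

\section{SOS lower bounds from low-degree lower bounds}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $p=7C_1L$. Let $D_1$ be as in Lemma~\ref{lem:root}, and let $D_2$ and $\Pi$ be as in Lemma~\ref{lem:trunc}, acting on functions of $I'\sim\nu'$. For a large enough absolute $C$ we have $D\ge64D_2$. Put $\delta=4D_2e^{-L}$, so that $\delta\le\eta\le1$.

\paragraph{Normalizing the relaxation.}
Add the $1\times1$ block $1$ to $A$, so that $\Lambda[A]\succeq0$ implies $\Lambda[1]\ge0$. Restrict all the matrices $A(x)$ to the span of their ranges, and let $r'\le2r$ be its dimension.

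Following~\cite{KW}, choose a probability distribution $\omega$ on $X$ maximizing $\det\omega[A]$. After a congruence we may assume $\omega[A]=\mathrm{Id}$. The derivative of $\ln\det$ as $\omega$ moves toward the point mass at $x$ is $\tr A(x)-r'$, and it is nonpositive. Hence $|A(x)|\le\tr A(x)\le r'$ for all $x$.

\paragraph{The candidate.}
We use pseudocalibration~\cite{BHK}, with $\Pi$ in place of the usual truncation:
\[
 \Lambda^0_I(x)=\Pr_\mu[x]\cdot(T^*\Pi\rho_x)(I).
\]
Since $\Pi$ is self-adjoint, every bounded $f$ satisfies
\begin{equation}\label{eq:cal}
 \E_{I\sim\nu}\Lambda^0_I[f(\cdot,I)]=\E_{(x,I')\sim\mu}\big(\Pi Tf(x,\cdot)\big)(I').
\end{equation}
If $f$ has degree at most $L$ in $I$, then $\Pi$ fixes $Tf(x,\cdot)$, and the right side equals $\E_{\mu_\tau}f$.

The total mass of $\Lambda^0_I$ is $h(I)$, where $h=T^*\Pi(\E_x\rho_x)$. This function has mean $1$, and $\|h\|_2\le\|(\E_x\rho_x)^{\le D}\|_2=K$.

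\paragraph{Approximate positivity.}
Let $B(I)$ be the orthogonal projection onto the span of the negative eigenvectors of $\Lambda^0_I[A]$. Let
\[
 \lambda(I)=-\big\langle\Lambda^0_I[A],B(I)\big\rangle
\]
be the sum of the absolute values of the negative eigenvalues. We claim that $\E_\nu\lambda\le\eta$.

By Lemma~\ref{lem:root}, $TB=FF^\top$ with $\|F^{>D_1}\|_2\le\sqrt{r'}\,(3/4)^{p/2}\le\sqrt{r'}\,e^{-C_1L}$. Also $|F|^2=\tr TB\le r'$. So Lemma~\ref{lem:trunc} gives $\|F-\Pi F\|_8\le\sqrt{r'}\,\delta$.

Set $P=(\Pi F)(\Pi F)^\top$. This matrix function is positive semidefinite and has degree at most $2D_2$. By Cauchy--Schwarz,
\[
 \|P-TB\|_4\le\|F-\Pi F\|_8\big(\|F\|_8+\|\Pi F\|_8\big)\le3r'\delta .
\]
We also have $|TB|\le\sqrt{r'}$ and $\|(TB)^{>D_1}\|_2\le\sqrt{r'}\,e^{-\tau D_1/2}\le\sqrt{r'}\,e^{-C_1L}$. So Lemma~\ref{lem:trunc} applies to $TB$ as well, and $\|TB-\Pi TB\|_4\le\sqrt{r'}\,\delta$.

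Thus $\mathcal E=P-\Pi TB$ has degree at most $2D_2$ and satisfies $\|\mathcal E\|_4\le4r'\delta$ under $\nu'$. The scalar function $|\mathcal E|^2$ has degree at most $4D_2\le D$. By the definition of the advantage,
\[
 \E_\mu|\mathcal E|\le\big(\E_\mu|\mathcal E|^2\big)^{1/2}\le\sqrt K\,\|\mathcal E\|_4\le4r'\delta\sqrt K .
\]
Now apply~\eqref{eq:cal} to $f(x,I)=\langle A(x),B(I)\rangle$:
\[
 \E_\nu\lambda=-\E_\mu\langle A(x),\Pi TB(I')\rangle
 =\E_\mu\langle A(x),\mathcal E(I')\rangle-\E_\mu\langle A(x),P(I')\rangle .
\]
The last expectation is nonnegative, because $\mu$ is a true distribution and both matrices are positive semidefinite. Therefore
\[
 \E_\nu\lambda\le4r'^2\delta\sqrt K\le64r^2D_2\sqrt K\,e^{-L}\le\eta .
\]

\paragraph{Exact positivity.}
Define $\Lambda_I=\Lambda^0_I+\lambda(I)\,\omega$. Then $\Lambda_I[A]=\Lambda_I^0[A]+\lambda(I)\,\mathrm{Id}\succeq0$, which gives (a). The correction has expected mass at most $\eta$, which gives (b) and (c).\qed

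\subsection{Objectives and instance-dependent constraints}

\begin{proof}[Proof of Corollary~\ref{cor:value}]
For every $I$ we have $\Lambda_I[\OBJ]\le\val_A(I)\,\Lambda_I[1]$. If $\Lambda_I[1]>0$, this follows by normalizing. If $\Lambda_I[1]=0$, add a point mass of weight $t>0$, normalize, and let $t\to0$.

Let $E$ be the event $\val_A(I)>\beta-\gamma$. Then $\val_A\le\beta-\gamma+3M\,1_E$. By parts (b) and (c) of Theorem~\ref{thm:main},
\[
 \beta-M\eta\le\E_\nu\Lambda_I[\OBJ]\le\beta-\gamma+M\eta+3M\big(K\sqrt{\Pr[E]}+\eta\big).
\]
Since $5M\eta\le\gamma/2$, we get $\sqrt{\Pr[E]}\ge\gamma/(6MK)$.
\end{proof}

The next corollary treats a penalty $f$ that vanishes on planted solutions. For SOS one can take $f$ to be the sum of the squares of the constraint polynomials.

\begin{corollary}\label{cor:constraints}
In the setting of Theorem~\ref{thm:main}, let $f(x,I)$ have degree at most $L$ in $I$, with $|f|\le M$ and $\E_{\mu_\tau}f=0$. Suppose that $\Lambda[A]\succeq0$ implies $\Lambda[f(\cdot,I)]\ge0$, for every $\Lambda$ and $I$. Then with probability at least $1-4(K^2-1)-\sqrt\eta$ over $I\sim\nu$, some $A$-pseudodistribution has $\pE[f(\cdot,I)]\le2M\sqrt\eta$.
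\end{corollary}
\begin{proof}
By (c) and Chebyshev's inequality, $\Lambda_I[1]\ge1/2$ except with probability $4(K^2-1)$. By (b) and Markov's inequality, $\Lambda_I[f]\le M\sqrt\eta$ except with probability $\sqrt\eta$. Now normalize $\Lambda_I$.
\end{proof}

\section{Random CSPs with arbitrary hard constraints}\label{sec:csp}

The low-degree calculations in this section and the next are standard; we include them for completeness. For $x,x'\in\{\pm1\}^n$, write $R=\langle x,x'\rangle/n$. For independent uniform $x,x'$ we have
\begin{equation}\label{eq:overlap}
 \E|R|^q\le(q/n)^{q/2}\quad(q\ge2),\qquad \E e^{anR^2/2}\le(1-a)^{-1/2}\quad(0\le a<1).
\end{equation}
Conditioning both vectors to lie in a set of density $e^{-\ell}$ multiplies the expectation of a nonnegative function by at most $e^{2\ell}$. This is all that the hard constraints will cost.

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
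An instance has $m=\Delta n$ independent coordinates, one per constraint. Each consists of $k$ independent uniform variables and $k$ uniform signs. To plant, draw $x$ uniformly from $X$, keep the variables of each constraint uniform, and choose its signs so that the $k$ literal values follow the given $(t-1)$-wise uniform distribution.

Let $c_S$ be the Fourier coefficients of that distribution's density. Then $|c_S|\le1$, and $c_S=0$ for $0<|S|<t$. Each coordinate has
\[
 \kappa(x,x')=\sum_{S\ne\emptyset}c_S^2R^{|S|},\qquad |\kappa|\le2^k|R|^t .
\]
By~\eqref{eq:adv} and~\eqref{eq:overlap},
\[
 \Adv_D^2\le e^{2\ell}\Big(1+\sum_{j=1}^D\big(2^ke\,t^{t/2}\Delta\,(j/n)^{t/2-1}\big)^j\Big)\le2e^{2\ell}
\]
whenever $D\le c\,n/\Delta^{2/(t-2)}$, for a small constant $c=c(k,t)$.

Add to $A$, as $1\times1$ blocks, the indicators of all assignments to all $k$-tuples of variables. The size remains $e^{O(\ell)}$, and every constraint now has pseudoprobability in $[0,1]$. Assume $\eps\le1$ and use resampling noise with $\tau=\eps$. Take $L$ to be a large constant multiple of $\ell$. Then $\eta=o(1)$ and $D=o(n/\Delta^{2/(t-2)})$.

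The noisy planted objective has mean at least $\beta-\eps/2$. Corollary~\ref{cor:value}, with $M=1$ and $\gamma=\eps/4$, shows that $\val_A>\beta-3\eps/4$ with probability $\Omega(e^{-2\ell})$.

Changing one constraint changes $\val_A$ by at most $1/m$, and $\ell=o(m)$. McDiarmid's inequality therefore gives $\E\val_A\ge\beta-3\eps/4-o(1)$. A second application gives $\val_A>\beta-\eps$ with high probability.
\end{proof}

\section{Spin glasses, tensors and cliques}\label{sec:apps}

\subsection{The Sherrington--Kirkpatrick model}

We use the planting and the reduction of Bandeira, Kunisky and Wein~\cite{BKW}. We first find a pseudodistribution that nearly lies in the kernel of a Gaussian matrix.

\begin{proof}[Proof of Theorem~\ref{thm:sk}]
Fix constants $\alpha,\delta\in(0,1)$ and let $m=\lfloor\alpha n\rfloor$. The instance is an $m\times n$ standard Gaussian matrix $G$, whose rows $g_i$ are the coordinates. To plant, draw $x$ uniformly from $X$ and draw the rows from $N(0,\mathrm{Id}-(1-\delta)xx^\top/n)$. A Gaussian integral gives
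\[
 1+\kappa=\big(1-(1-\delta)^2R^2\big)^{-1/2},\qquad 0\le\kappa\le\delta^{-1/2}.
\]

Let $D=o(n)$, and first take $x,x'$ uniform on the cube. For a small constant $R_0=R_0(\alpha)$ and $|R|\le R_0$,
\[
 \sum_{j\le D}\binom mj\kappa^j\le(1+\kappa)^m\le e^{(1+\alpha)nR^2/4},
\]
and the right side has bounded expectation by~\eqref{eq:overlap}. The event $|R|>R_0$ has probability $e^{-\Omega(n)}$, and on it the sum is at most $(en/D)^D\delta^{-D/2}=e^{o(n)}$. After conditioning on $X$, we get $\Adv_D=O(e^\ell)$.

Add the block $xx^\top$ to $A$. Use resampling noise with $\tau=\delta$ and take $L=\lceil10\ell\rceil$. Then $D=o(n)$ and $\eta\le e^{-\ell}$. Consider
\[
 \OBJ=-\frac1{mn}\sum_{i}\langle g_i,x\rangle^2\cdot1\big[|g_i|^2\le2n\big].
\]
It has degree $1$ in the rows, with $|\OBJ|\le2n$ and $\val_A\le0$. Its noisy planted mean is at least $-3\delta/2$. By Corollary~\ref{cor:value}, $\val_A>-2\delta$ with probability at least $e^{-3\ell}$. Some row has $|g_i|^2>2n$ only with probability $e^{-\Omega(n)}$. So with probability at least $e^{-3\ell}/2$,
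\[
 V(G):=\inf_{\pE}\big(\pE|Gx|^2\big)^{1/2}\le\sqrt{2\delta}\,n .
\]

We have $\pE|Gx|^2=|G\Sigma^{1/2}|^2$, where $\Sigma=\pE xx^\top$ is positive semidefinite with trace $n$. Hence $V$ is $\sqrt n$-Lipschitz. Since $\ell=o(n)$, Gaussian concentration gives $V(G)<2\sqrt\delta\,n$ with high probability.

Also with high probability, $G^\top G\succeq\frac14(1-\sqrt\alpha)^2n\,Q$, where $Q$ is the projection onto the row space of $G$. So some $A$-pseudodistribution has
\[
 \pE[x^\top Qx]\le\frac{16\delta n}{(1-\sqrt\alpha)^2}.
\]

The kernel of $G$ and the span of the top $n-m$ eigenvectors of $W$ are both uniformly random subspaces of dimension $n-m$. Couple $G$ and $W$ so that they coincide. If $\sigma$ is the $(n-m)$th largest eigenvalue of $W$, then $W\succeq\sigma\,\mathrm{Id}-2\|W\|_{\mathrm{op}}Q$. Therefore
\[
 \frac1n\pE[x^\top Wx]\ge\sigma-\frac{32\,\delta\,\|W\|_{\mathrm{op}}}{(1-\sqrt\alpha)^2}.
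\]
With high probability $\|W\|_{\mathrm{op}}\le3$. By the semicircle law, taking $\alpha$ close to $1$ makes $\sigma\ge2-\eps/2$ with high probability. Then take $\delta$ small enough.
\end{proof}

\subsection{Random tensors}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Add the blocks $1\pm x^e$ for $e\in[n]^k$, where $x^e=x_{e_1}\cdots x_{e_k}$. Use resampling noise with $\tau=1$, and let $L$ be a large constant multiple of $\ell$. Then $D=\ell\polylog n$.

Plant a uniform $x$ by giving the entry $G_e$ mean $\theta x^e$, where $\theta^2=c\,n^{-k/2}D^{1-k/2}$ and $c=c(k)$ is small. Then $\kappa_e=\theta^2x^e(x')^e$. Every monomial in the $\kappa_e$ has nonnegative expectation, and $\sum_e\kappa_e=\theta^2n^kR^k$. So~\eqref{eq:adv} and~\eqref{eq:overlap} give
\[
 \Adv_D^2\le\sum_{j\le D}\frac{\E(\theta^2n^kR^k)^j}{j!}
 \le1+\sum_{j=1}^D\big(e\,k^{k/2}\theta^2n^{k/2}j^{k/2-1}\big)^j\le2 .
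\]

The noisy planted mean of $\langle G,x^{\otimes k}\rangle$ is
\[
 \beta=e^{-1/2}\theta n^k=\Theta\big(n^{3k/4}D^{-(k-2)/4}\big).
\]
Corollary~\ref{cor:value}, with $M=n^k$ and $\gamma=\beta/2$, gives $\val_A>\beta/2$ with probability $n^{-O(1)}$.

Changing one entry of $G$ changes $\val_A$ by at most $2$, and $\beta\ge n^{(k+1)/2}/\polylog n$. By McDiarmid's inequality, $\val_A\ge\beta/2-O(n^{k/2}\sqrt{\ln n})>\beta/4$ with high probability.
\end{proof}

\subsection{Cliques of a prescribed size}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Let $\nu'=G(n,1/(1+e))$, and plant a clique on a uniformly random $k$-subset $x$. Apply thinning of rate $\tau=1$ to the indicators of \emph{non-edges}. This only adds edges, so it preserves the clique, and it turns $\nu'$ into $G(n,1/2)$.

Let $u=|x\cap x'|$. We have $\kappa=e$ for the $\binom u2$ pairs inside $x\cap x'$, and $\kappa=0$ for all other pairs. Each value $u$ has probability at most $(k^2/n)^u\le n^{-2\delta u}$. The sum in~\eqref{eq:adv} equals $1$ for $u\le1$, and for $u\ge2$ it is at most $\min(e^{u^2},u^{4D})$.

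Suppose $D\le\delta^2\ln^2n/(4\ln\ln n)$. Then this minimum is at most $n^{\delta u}$: use the first bound for $u\le\delta\ln n$ and the second for larger $u$. Hence
\[
 \Adv_D^2\le1+\sum_{u\ge2}n^{-\delta u}=1+o(1).
\]

Add the blocks $x_ix_j$ to $A$, viewing $x$ as a $0/1$ vector, and take $L=\lceil10\ell\rceil$. For large $n$, the degree $D$ satisfies the bound above and $\eta\le e^{-7\ell}$. Apply Corollary~\ref{cor:constraints} with $M=n^2$ and with $f$ the number of non-edges inside $x$. The resulting pseudoexpectation is at most $2n^2e^{-7\ell/2}\le e^{-\ell}$.
\end{proof}

\section{Conclusions}\label{sec:concl}

For product null distributions and noise-tolerant problems, a low-degree calculation is enough to prove an SOS lower bound. It also rules out every other semidefinite relaxation of comparable size, and hard constraints on the solution come with it.

Several questions remain. Constraints that depend on the instance are satisfied here only up to an error exponentially small in $L$, and only if the noise preserves them. We do not know a general condition under which they can be made exact. In particular, our theorem does not give the exact objective identities of~\cite{KOS}, or the exact clause-pattern counts asked about there.

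Our noise acts on one coordinate at a time, whereas~\cite{HKP} also allows schemes such as resampling all edges at a vertex. It would be useful to cover those, and null distributions that are not products.

Finally, the factor $(\ln L/\tau)^C$ in Theorem~\ref{thm:main} comes from both Lemma~\ref{lem:root} and Lemma~\ref{lem:trunc}. We do not know whether $D=O_\tau(L)$ suffices.

\end{document}
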